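\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title[An inviscid limit which does not solve Euler]{The vanishing viscosity limit of Navier--Stokes with a fixed initial datum need not solve the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a divergence-free $u_0\in L^2(\T^2)$ such that the Leray--Hopf solutions of the unforced Navier--Stokes equations with this one datum converge weakly, along a sequence $\nu_n\to0$, to a field which is not a weak solution of the Euler equations. The same holds on $\T^3$. Thus the measure-valued solutions of DiPerna and Majda cannot be replaced by weak solutions in the description of the inviscid limit.
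\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $d\in\{2,3\}$ and let $u_0\in L^2(\T^d;\R^d)$ be divergence-free. For each $\nu>0$ the Navier--Stokes equations
\begin{equation}\label{NS}\tag{$\nu$-NS}
\partial_tu+\nabla\cdot(u\otimes u)+\nabla p=\nu\Delta u,\qquad\nabla\cdot u=0,\qquad u(0)=u_0,
\end{equation}
have a Leray--Hopf solution $u^\nu$, whose energy is bounded independently of $\nu$. Weak limits as $\nu\to0$ therefore exist along subsequences. One would like to know that they solve the Euler equations
\begin{equation}\label{E}\tag{E}
\partial_tu+\nabla\cdot(u\otimes u)+\nabla p=0,\qquad\nabla\cdot u=0.
\end{equation}

Weak convergence does not allow one to pass to the limit in $u^\nu\otimes u^\nu$. For this reason DiPerna and Majda \cite{DM} introduced measure-valued solutions, and proved that the inviscid limit is always a solution in that sense. In their examples the oscillations are already present in the sequence of initial data. It has remained open whether the equations can generate, from a fixed datum and without a force, a defect which prevents the limit from solving \eqref{E}. Even for $d=2$, De Rosa and Park \cite{DRP} describe the persistence of oscillations or concentrations as a scenario not yet excluded. We show that it occurs.

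\subsection{Main result}
\begin{mainthm}[An inviscid limit which does not solve Euler]
Let $d\in\{2,3\}$ and $\eta>0$. There exist a divergence-free $u_0\in L^2(\T^d)$ and a sequence $\nu_n\to0$ such that the Leray--Hopf solutions $u^{\nu_n}$ with datum $u_0$ are unique, and converge weakly-$*$ in $L^\infty([0,1];L^2)$ to a field $\bar u$ with the following properties.
\begin{enumerate}
\item[(i)] $\bar u$ is not a weak solution of \eqref{E} on $(0,1)\times\T^d$.
\item[(ii)] $\|\bar u\|_{L^2L^2}\le\eta\|u_0\|_{L^2}$, although $\nu_n\int_0^t\|\nabla u^{\nu_n}\|_{L^2}^2\to0$ for every $t<1$.
\item[(iii)] The average of $\|\bar u(t)\|_{L^2}^2$ is larger over $(\frac13,1)$ than over $(0,\frac13)$.
\end{enumerate}
\end{mainthm}

The datum has no regularity that we know of beyond $L^2$, and the sequence $\nu_n$ is not explicit. We make no claim about smooth data or vortex sheets.

\subsection{Previous work on compactness}
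The limit is known to solve \eqref{E} under further assumptions. This is the case while a Lipschitz solution exists \cite{BDS}, for shear flows \cite{BTW}, and under uniform bounds on structure functions \cite{CV}. For $d=2$ it suffices that the vorticity lie in $L^p$ with $p>1$ \cite{DM2}, or be a measure of one sign \cite{De,Ma}. Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} showed that in two dimensions strong convergence is equivalent to conservation of energy by the limit. Galeati \cite{Ga} obtained well-posedness of the planar Euler equations for generic $L^2$ data. Theorem \ref{main} shows that finite energy alone does not identify the limit as a solution.

\subsection{Previous work on counterexamples}
Every measure-valued solution is generated by weak solutions of \eqref{E} \cite{SW}, but these come from convex integration and not from \eqref{NS}. For Navier--Stokes with forces depending on $\nu$, anomalous dissipation and other losses of energy are constructed in \cite{BD,Ch,CP}. For a passive scalar, failure of selection is shown in \cite{CCS,HT}. In particular, Huysmans and Titi \cite{HT} construct a limit which loses its energy by weak convergence alone, and later recovers it. Their equation is linear, so the limit still solves it, and their velocity field may be chosen freely.

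\subsection{Further comments}
The plan of the proof is taken from \cite{HT}. A fixed viscosity does not see a perturbation which is small in the weak topology, while a fixed smooth inviscid flow does not see a small enough viscosity. One may therefore add finer structures and choose smaller viscosities in alternation. In \cite{HT} the structures are added to a prescribed velocity. Here they must be hidden in the initial datum, with summable energies, and each stage must solve \eqref{E} exactly.

We use flows made of thin layers which slide along one another, and call their limit a \emph{laminate}. A laminate is described by a Vlasov equation on each curve of a moving foliation. We alternate two operations. \emph{Realisation} turns a laminate into a smooth solution of \eqref{E} with layers of small period $\lambda$. \emph{Refinement} regards the initial velocity of that solution as the mean velocity of a new laminate, whose curves cross the old layers at a small angle. Free streaming along the new curves then removes the oscillation of period $\lambda$ from the mean flow. The additional energy is as small as we wish.

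Several other ideas are borrowed. Laminates are relatives of Brenier's generalised flows \cite{Br}, and a layer construction with freedom in the normal direction appears in \cite{EFM}. Prescribing the fields and solving for the distribution function goes back to Bernstein, Greene and Kruskal \cite{BGK}. Here it amounts to surjectivity of an adjoint ray transform, in the spirit of \cite{PU}. As in \cite{Gr}, we use approximate solutions of arbitrarily high order. Our flows are too unstable for Gr\"onwall's inequality, and we correct them using the second variation of the action \cite{Ar,Br} together with a local form of Rayleigh's inflection point argument.

\subsection{Outline of paper}
Sections \ref{s2} and \ref{s3} contain notation and known results. Section \ref{s4} reduces the theorem to an inviscid statement. Section \ref{s5} introduces laminates, and Section \ref{s6} realises them. Section \ref{s7} contains the refinement and the proof of Theorem \ref{main}.

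\section{Notation and definitions}\label{s2}

We write $\T=\R/\mathbb Z$ and $(x,y)\in\T^2$. The time interval is $[0,1]$, and $L^pH^k=L^p([0,1];H^k)$. The integral over $s\in\T$ is denoted by $\oint$, and $\partial_s^{-1}$ is the primitive of mean zero. For a real number $v$ we put $\av v=(1+v^2)^{1/2}$. A \emph{symbol of order $m$} is a smooth function of $v$ and other variables such that every derivative containing $j$ differentiations in $v$ is $O(\av v^{m-j})$.

\begin{definition}[Weak solution]
A divergence-free $u\in L^2L^2$ is a weak solution of \eqref{E} if $\iint u\cdot\partial_t\chi+u\otimes u:\nabla\chi=0$ for all divergence-free $\chi\in C_c^\infty((0,1)\times\T^d)$. Weak solutions form a strongly closed subset of $L^2L^2$.
\end{definition}

\begin{definition}[Orders of magnitude]
A quantity depending on $\lambda\to0$ is \emph{slow} if it is $O(\lambda^{-\kappa})$ for every $\kappa>0$, \emph{moderate} if it is $O(\lambda^{-N})$ for some $N$, and \emph{negligible} if it is $O(\lambda^N)$ for every $N$. For a smooth function these words refer to each of its $C^k$ norms. We write $X\lesssim Y$ if $X\le CY$ with $C$ slow.
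\end{definition}

\section{Necessary background}\label{s3}

\begin{theorem}[The planar Navier--Stokes equations]\label{2D}
For divergence-free $u_0\in L^2(\T^2)$, \eqref{NS} has a unique Leray--Hopf solution $u^\nu[u_0]$, and it satisfies the energy equality. Moreover:
\begin{enumerate}
\item[(a)] If $\nu$ is fixed and $u_0^k\rightharpoonup u_0$ in $L^2$, then $u^\nu[u_0^k]\to u^\nu[u_0]$ in $L^2L^2$.
\item[(b)] If $u$ is a smooth solution of \eqref{E}, then $u^\nu[u(0)]\to u$ in $L^\infty L^2$ as $\nu\to0$.
\item[(c)] $(u^\nu[u_0],0)$ is the only Leray--Hopf solution on $\T^3$ with datum $(u_0,0)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For the first statement see \cite{Te}. Part (a) follows from the energy bound, the Aubin--Lions lemma and uniqueness. Part (b) is the energy estimate for $u^\nu-u$. For (c) see \cite{BLNNT,BTW}.
\end{proof}

\begin{theorem}[Calder\'on--Vaillancourt \cite{CaV}, Beals \cite{Be}]\label{psido}
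Let $b(z,z',\zeta)$ be smooth on $\R^6$, and bounded with all its derivatives. The pseudodifferential operator with amplitude $b$ has norm at most $C\|b\|_{C^k}$ on $L^2(\R^2)$, with $C,k$ absolute. If it is invertible on $L^2$, its inverse is of the same type, and hence is continuous on the Schwartz space.
\end{theorem}

\section{Vanishing viscosity}\label{s4}

The following is the scheme of \cite[Section 4]{HT}, with the initial datum in place of the advecting field. It is the only part of the construction in which viscosity appears.

\begin{theorem}[Control of the limit]\label{scheme}
Let $\mathfrak F$ be a set. Suppose that each $\cL\in\mathfrak F$ is assigned a smooth divergence-free field $\bar u[\cL]$ on $[0,1]\times\T^2$ and a number $e[\cL]$. Suppose that for every $\cL\in\mathfrak F$ and $\eta>0$ there are sequences $\cL_V\in\mathfrak F$ and $u_V$, the latter smooth solutions of \eqref{E}, such that:
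\begin{enumerate}
\item[\textbf{P.1}] $u_V(t)\rightharpoonup\bar u[\cL](t)$ in $L^2$ for each $t$, and $\|u_V(0)\|_{L^2}^2\to e[\cL]$;
\item[\textbf{P.2}] $\bar u[\cL_V](0)=u_V(0)$;
\item[\textbf{P.3}] $|e[\cL_V]-e[\cL]|\le\eta$ and $\|\bar u[\cL_V]-\bar u[\cL]\|_{L^2L^2}\le\eta$.
\end{enumerate}
Then for every $\cL_1\in\mathfrak F$ and $\eta>0$ there are $u_0\in L^2$, $\nu_n\to0$ and $\bar u$ with
\begin{gather*}
u^{\nu_n}[u_0]\rightharpoonup\bar u\ \text{ in }L^2L^2,\qquad\|u^{\nu_n}[u_0]\|_{L^2L^2}\to\|u_0\|_{L^2},\\
\|\bar u-\bar u[\cL_1]\|_{L^2L^2}\le\eta,\qquad\big|\|u_0\|_{L^2}^2-e[\cL_1]\big|\le\eta.
\end{gather*}
\end{theorem}
\begin{proof}
Put $\eta_n=4^{-n}\eta$. Let $d_*$ metrise the weak topology on the ball of squared radius $e[\cL_1]+\eta$ in $L^2$, and let $\{\chi_j\}$ be dense in $L^2L^2$.

Given $\cL_n$, apply the hypothesis with $\eta_n$ and set $u_n=u_V$, $\cL_{n+1}=\cL_V$ for a large $V$. By P.1 we may require
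\[
\big|\|u_n(0)\|^2-e[\cL_n]\big|\le\eta_n,\qquad|(u_n-\bar u[\cL_n],\chi_j)|\le1/n\quad(j\le n).
\]
If $n\ge2$, then $u_V(0)\rightharpoonup u_{n-1}(0)$ by P.2, so that
\[
\|u_V(0)-u_{n-1}(0)\|^2\to e[\cL_n]-\|u_{n-1}(0)\|^2\le2\eta_{n-1}.
\]
Given positive numbers $r_1,\dots,r_{n-1}$, we may therefore also require
\[
\|u_n(0)-u_{n-1}(0)\|^2\le3\eta_{n-1},\qquad d_*(u_n(0),u_{n-1}(0))\le2^{-n}\min_{k<n}r_k.
\]
Next use Theorem \ref{2D}(b) to choose $\nu_n<1/n$ with $\|u^{\nu_n}[u_n(0)]-u_n\|_{L^2L^2}\le1/n$. Then use Theorem \ref{2D}(a) to choose $r_n>0$ such that $\|u^{\nu_n}[w]-u_n\|_{L^2L^2}\le2/n$ whenever $d_*(w,u_n(0))\le r_n$.

The data $u_n(0)$ converge strongly to some $u_0$, and $d_*(u_0,u_n(0))\le r_n$ for every $n$. Hence $u^{\nu_n}[u_0]-u_n\to0$ strongly. The fields $\bar u[\cL_n]$ converge strongly to some $\bar u$, and $u_n-\bar u[\cL_n]\rightharpoonup0$. Since each $u_n$ conserves energy, the conclusions follow.
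\end{proof}

\section{Laminates}\label{s5}

We begin with particles which slide along one moving curve $x=\Phi(t,s)$, $y=s$, under a pressure $p$.

\begin{definition}[Leaf]
A \emph{leaf} is a pair $(\Phi,p)$ of smooth functions of $(t,s)\in[0,1]\times\T$. It is \emph{small} if $\|(\nabla_{t,s}\Phi,p)\|_{C^{N_0}}<\delta_0$, where $N_0,\delta_0$ are absolute constants fixed in the next two propositions. We put $\gamma=(1+\Phi_s^2)^{1/2}$. A \emph{stream} is a solution $a(t,s)$ of
\begin{equation}\label{stream}
Da+\Phi_sA+p_s=0,\qquad D=\partial_t+a\partial_s,\qquad A=D^2\Phi.
\end{equation}
Its particles have velocity $(D\Phi,a)$, and
\begin{equation}\label{A}
\gamma^2A=\Phi_{tt}+2a\Phi_{ts}+a^2\Phi_{ss}-\Phi_sp_s.
\end{equation}
\end{definition}

We extend $\Phi-\Phi(0,0)$ and $p$ to $t\in[-1,2]$, vanishing near $t=-1$, by a fixed linear operator which is continuous in every $C^k$ \cite{Se}. In this section each constant may depend on finitely many derivatives of the leaf. The constructions are smooth in the leaf, and their derivatives with respect to it obey bounds of the same kind.

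The point of the next proposition is that a time derivative costs no power of $v$.

\begin{proposition}[Streams]\label{streams}
A small leaf has streams $a(t,s,v)$, $v\in\R$, and labels $\ell(t,s,v)$, with $D\ell=0$ and $\ell_s=\gamma^2a_v$. For a suitable function $\tau(t)$, the functions
\[
\tau-t,\qquad a-v,\qquad\varrho=\ell-s+v\tau
\]
are $s$-periodic symbols of orders $0,1,0$. Any fixed number of their seminorms are $O(\delta_0)$ if $N_0$ is large.
\end{proposition}
\begin{proof}
Equation \eqref{stream} is the Euler--Lagrange equation of $\frac12\dot s^2+\frac12(\Phi_t+\Phi_s\dot s)^2-p$. Let $S$ solve its Hamilton--Jacobi equation, with $S=vs-v^2t/2$ near $t=-1$. Define $a$ and $\ell$ by $S_s=\gamma^2a+\Phi_s\Phi_t$ and $\ell=S_v$. The identities follow by differentiation.

To construct and estimate $S$, put
\[
L=\oint\gamma,\qquad\tau=-1+\int_{-1}^tL^{-2},\qquad z=L^{-1}\int_0^s\gamma+z_0(t).
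\]
The Lagrangian becomes $\frac12L^2\dot z^2+B(t,z)\dot z+W_0(t,z)$. We choose $z_0$ so that $B=\Gamma_z$ with $\Gamma$ periodic. Then $S=\Gamma+vz-v^2\tau/2+R$, where
\[
R_\tau+vR_z+\tfrac12R_z^2+W=0.
\]
Here $W$ is small and independent of $v$, and $R=W=0$ near $\tau=-1$. In the variable $z-v\tau$, the method of characteristics gives a solution whose derivatives in $z$ and $v$ are bounded uniformly in $v$.

For $|v|\ge1$ there is also a formal solution $\sum_{j\ge0}v^{-j}R_j(\tau,z)$, vanishing near $\tau=-1$, with $\partial_zR_0=0$. Indeed, the equation at order $v^{-j}$ determines the mean of $\partial_\tau R_j$, and then $\partial_zR_{j+1}$. The difference between $R$ and the $M$th partial sum solves a linear transport equation with source $O(v^{-M})$. Hence it is $O(v^{-M})$ with all derivatives in $z,v$, and by that equation each derivative in $\tau$ costs one power of $v$. As $M$ is arbitrary, $R$ is a symbol of order $0$. Each bound contains a norm of $W$ as a factor, and derivatives with respect to the leaf are treated like those in $z$. The claims follow.
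\end{proof}

\begin{definition}[Profile]
A \emph{profile} is a signed measure $f=g(\sigma,v)\,dv+F(dv)$. Here $g$ is smooth and periodic in $\sigma$ and Schwartz in $v$, while $F$ is independent of $\sigma$ and $\int\av v^4|dF|<\infty$. The norms of $f$ are this integral and the Schwartz seminorms of $g$. On a small leaf we define, for $j\le4$,
\[
M_j=\int a^j\,\ell_s\,f(\ell,dv),\qquad\cA=\int A\,\ell_s\,f(\ell,dv).
\]
\end{definition}

By Proposition \ref{streams} these moments are smooth in $(t,s)$, with bounds linear in the norms of $f$. From \eqref{stream} and $D\ell=0$ we obtain
\begin{equation}\label{moments}
\begin{gathered}
\partial_tM_0+\partial_sM_1=0,\\
\gamma\partial_tM_1+2\gamma_tM_1+\partial_s(\gamma M_2)+\gamma^{-1}M_0(p_s+\Phi_s\Phi_{tt})=0,\\
\frac d{dt}\oint\tfrac12\gamma^2M_2=-\oint\big(M_1(p_s+\Phi_s\Phi_{tt})+\gamma\gamma_tM_2\big).
\end{gathered}
\end{equation}

Next we show that the profile can produce any density, at all times simultaneously.

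\begin{proposition}[Prescribed density]\label{radon}
On a small leaf, let $r(t,s)$ be smooth with $\oint r$ independent of $t$, and let $c_1,c_2\in\R$. There is a Schwartz profile $g$, linear and continuous in $(r,c_1,c_2)$, with
\[
M_0=r,\qquad\oint M_1\big|_{t=0}=c_1,\qquad\oint\gamma^2M_2\big|_{t=0}=c_2.
\]
\end{proposition}
\begin{proof}
Suppose first that $\oint r=0$, and ignore $c_1,c_2$. Use coordinates $z=(\tau,s)\in\R^2$, and cut $\varrho$ off outside a neighbourhood of $t\in[0,1]$. Let $\chi$ be smooth, zero on $[-\frac14,\frac14]$, and one outside $[-\frac12,\frac12]$. Define
\[
\mathcal Iq(z)=\int e^{2\pi i(z\cdot\zeta+\phi(z,\zeta))}\hat q(\zeta)\,d\zeta,\qquad\phi=\chi(\zeta_2)\,\zeta_2\,\varrho(z,-\zeta_1/\zeta_2).
\]
We have $|\partial_z^\alpha\partial_\zeta^\beta\phi|\le C\av{\zeta_2}^{1-|\beta|}$, with $C=O(\delta_0)$ for any fixed number of derivatives. By integration by parts, $\mathcal I$ and $\mathcal I^*$ preserve the Schwartz space.

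In the kernel of $\mathcal I\mathcal I^*$ make Kuranishi's substitution
\[
\zeta'=\zeta+\int_0^1\nabla_z\phi(z'+u(z-z'),\zeta)\,du.
\]
This shows that $\mathcal I\mathcal I^*$ is pseudodifferential with amplitude $|\det\partial\zeta/\partial\zeta'|$. The amplitude has bounded derivatives and is $1+O(\delta_0)$ in any fixed $C^k$. By Theorem \ref{psido}, $\mathcal I^*(\mathcal I\mathcal I^*)^{-1}$ is a right inverse of $\mathcal I$ on the Schwartz space.

Extend $\partial_s^{-1}r$ in time and write it as the sum of the integer translates in $s$ of some $r_0\in C_c^\infty(\R^2)$. Solve $\mathcal Iq=r_0$. Poisson summation and the substitution $\zeta=(-kv,k)$ give
\[
\partial_s^{-1}r=c(t)+\int G(\ell,v)\,dv,\qquad G(\sigma,v)=\sum_{k\ne0}|k|\,\hat q(-kv,k)\,e^{2\pi ik\sigma}.
\]
Thus $\mathcal Gr=\partial_\sigma G$ is a Schwartz profile with density $r$.

For the general case take Schwartz functions $g_j(v)$ with $\int v^ig_j=\delta_{ij}$ for $0\le i,j\le2$. The profile $g_j-\mathcal G(M_0[g_j]-\delta_{0j})$ has density $\delta_{0j}$. For $j=1,2$, its values of $(c_1,c_2)$ form a matrix $\mathrm{Id}+O(\delta_0)$. We add a suitable combination of these three profiles.
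\end{proof}

We now stack the leaves. A triple $(\Phi,p,f)$ depending smoothly on $\theta\in\R$ is \emph{symmetric} if $\Phi-\theta$ is odd and $1$-periodic in $\theta$, and $p,f$ are even and $1$-periodic. Incompressibility and the balance of $x$-momentum read
\begin{equation}\label{lam}
\Phi_\theta=M_0,\qquad p_\theta=-\cA.
\end{equation}
The next proposition solves these equations exactly, without moving the leaves. Its norms are suprema in $\theta$ of derivatives in $t$, $s$, and an optional parameter $\eps$. No derivative in $\theta$ is needed.

\begin{proposition}[Correction]\label{correction}
Consider a sequence of symmetric triples whose leaves converge, in all these norms, to a compact family of small leaves. Suppose that $h=\Phi_\theta>0$, that $\oint h$ is independent of $t$, and that
\[
\int_0^1m\,d\theta\ \text{ is bounded},\qquad m(\theta)=\sup_{t,\eps}\oint(h+|M_1|).
\]
Let $j(s,\theta)$ be even and periodic in $\theta$, with $h_t(0)+j_s=0$, and put
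\[
r=(h-M_0,\ p_\theta+\cA,\ j-M_1(0)).
\]
Suppose that every norm of $r$, multiplied by any polynomial in the norms of $(h,f)$, tends to zero. Then eventually there are $q$ and a Schwartz $g$ such that $(\Phi,p+q,f+g)$ is symmetric, solves \eqref{lam}, and has $M_1(0)=j$. Each norm of $(q,g)$ is bounded by such a product.

At a solution, the derivative of $(M_0,p_\theta+\cA)$ with respect to $(q,g)$ has a continuous right inverse on pairs $(r_0,r_1)$ with $r_0$ even, $r_1$ odd, and $\partial_t\oint r_0=0$.
\end{proposition}
\begin{proof}
By Proposition \ref{radon} we first arrange that $M_0=h$ and $\oint M_1(0)=\oint j$. Then $M_1(0)=j$ by \eqref{moments}. Let $r_1=p_\theta+\cA$ be the remaining error.

Given a small $q$, replace $p$ by $p+q$, and use Proposition \ref{radon} to restore $M_0$ and the two initial integrals. By \eqref{moments}, $M_1$ then changes by some $c(t,\theta)$ and $\gamma M_2$ by some $N(t,s,\theta)$, where
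\begin{equation}\label{cN}
\begin{gathered}
\gamma c_t+2\gamma_tc+N_s+hq_s/\gamma=0,\\
\frac d{dt}\oint\tfrac12\gamma N=-\oint(M_1q_s+c\,\Phi_s\Phi_{tt}+\gamma_tN),
\end{gathered}
\end{equation}
and $c=\oint\gamma N=0$ at $t=0$. By \eqref{A}, it remains to solve
\begin{equation}\label{q}
Xq+\gamma^{-2}(2c\,\Phi_{ts}+N\Phi_{ss}/\gamma)=-r_1,\qquad X=\partial_\theta-\gamma^{-2}h\Phi_s\partial_s.
\end{equation}
This system is linear. We impose $q=0$ at $\theta=0$ and solve on $0\le\theta\le\frac12$. By parity and uniqueness the solution is even about both endpoints, and so is periodic.

Let $w=q_s/\gamma$ and $Y(\theta)=\sup|w(\cdot,\theta)|$. The mean of the first equation in \eqref{cN} is an ordinary differential equation for $c$. That equation then gives $N_s$, and the second gives the mean of $N$. Thus \eqref{cN} has a unique solution, and
\[
|c|+|c_t|+|N|+|N_s+hw|\le CmY.
\]
Since $\gamma_\theta=\Phi_sh_s/\gamma$, the terms containing $h_s$ cancel in the commutator
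\[
[X,\gamma^{-1}\partial_s]=\gamma^{-4}h\Phi_{ss}\;\gamma^{-1}\partial_s.
\]
Therefore $|Xw|\le C(h|w|+mY+|\partial_sr_1|)$. Along a characteristic of $X$ we have $X\Phi=h/\gamma^2$, and so $\int h\,d\theta\le1$. Gr\"onwall's inequality, first along characteristics and then for $Y$, gives
\[
Y\le C\exp\Big(C\int m\,d\theta\Big)\sup|\partial_sr_1|.
\]

For higher derivatives apply $\gamma^{-1}\partial_s$, $\partial_t$ and $\partial_\eps$. Argue by induction on the total order, and then on the number of derivatives in $(t,\eps)$. The unknown derivative again has coefficients $Ch$ and $Cm$. Derivatives of $h$ and $M_1$ multiply only quantities already estimated, because $[X,\partial_t]$ and $[X,\partial_\eps]$ are multiples of $\partial_s$. The bounds are therefore polynomial. The same estimates make Picard iteration converge, and $q$ and its $\theta$-derivatives are recovered from \eqref{q}. Proposition \ref{radon} gives the bounds on $g$.

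The last assertion follows from the same steps, with differences replaced by derivatives. The system \eqref{cN}--\eqref{q} is unchanged.
\end{proof}

\begin{definition}[Laminate]
A \emph{laminate} is a symmetric solution of \eqref{lam} with small leaves such that:
\begin{enumerate}
\item[\textbf{L.1}] $f=g(\sigma,v)+F(v)$ with $F$ a symbol of order $-10$, and $f\ge c\av v^{-10}$ for some $c>0$;
\item[\textbf{L.2}] with $[\Phi]=\sum_{k=1}^3|\nabla_{t,s}^k\Phi|$ and $\Theta=M_2-M_1^2/M_0$, we have everywhere
\[
t^2[\Phi]^2(M_0+M_4)<c_0\min(M_0,\Theta).
\]
\end{enumerate}
Here $c_0$ is an absolute constant fixed in Proposition \ref{apriori}. The mean flow and the energy are defined by
\begin{gather*}
\bar u(t,\Phi,s)=(\Phi_t+\Phi_sM_1/M_0,\ M_1/M_0),\\
e=\int_0^1\oint\big(\Phi_t^2M_0+2\Phi_t\Phi_sM_1+\gamma^2M_2\big)\big|_{t=0}\,d\theta.
\end{gather*}
The field $\bar u$ is divergence-free by \eqref{moments}. As $\ell_s\,dv=\gamma^2da$, the initial distribution of the speed $a$ has density $P(s,\theta,a)=\gamma^2f(\ell,v)|_{t=0}$.
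\end{definition}

Refinement will widen this distribution slightly. We keep room for this by working with families. Let $T_\eps P(a)=e^{-2\eps}P(e^{-\eps}a)$. This operation multiplies mass by $e^{-\eps}$ and preserves momentum, and $(\partial_\eps+2+a\partial_a)T_\eps P=0$.

\begin{definition}[Heating family]
A \emph{heating family} $\cL$ is a smooth family of laminates, indexed by $\eps\in[0,\eps_*]$, such that $\Phi(0)$ and $\bar u(0)$ are independent of $\eps$ and
\begin{equation}\label{heat}
(\partial_\eps+2+a\partial_a)P^\eps\ge c\av a^{-10}\quad\text{for some }c>0.
\end{equation}
We let $\mathfrak F$ be the set of heating families, and $\bar u[\cL],e[\cL]$ the mean flow and energy at $\eps=0$.
\end{definition}

\begin{proposition}[A first family]\label{base}
There are $\cL\in\mathfrak F$ with $e[\cL]$ bounded below and $\|\bar u[\cL]\|_{L^2L^2}$ positive but arbitrarily small, such that $\bar u[\cL]=0$ for $t\le\frac13$.
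\end{proposition}
\begin{proof}
Let $F_*$ be the probability density proportional to $\av v^{-10}$, and put
\[
f^\eps=T_\eps F_*+\int_0^\eps T_{\eps'}F_*\,d\eps',\qquad0\le\eps\le1.
\]
Then $f^\eps$ has mass one and momentum zero, and $(\partial_\eps+2+v\partial_v)f^\eps=F_*$. With $\Phi=\theta$ and $p=0$, this is a heating family.

Now take $\Phi=\theta+\delta\chi(t)\sin2\pi\theta\sin2\pi s$, where $\chi\not\equiv0$ is smooth and vanishes for $t\le\frac13$. Apply Proposition \ref{correction} with $j=0$ as $\delta\to0$. The corrections are $O(\delta)$, so L.1, L.2 and \eqref{heat} persist, and $\bar u=O(\delta)$. By \eqref{moments}, $M_1=0$ for $t\le\frac13$. Finally $\bar u\not\equiv0$, since $\Phi_t\not\equiv0$.
\end{proof}

\section{Realisation}\label{s6}

Fix a laminate $(\Phi,p,f)$. We place its streams side by side, using a fast variable $\alpha=\theta/\lambda\in\T$ and the rule $v=V\cos2\pi\alpha$, with $V\to\infty$. For a function of $\alpha$, brackets $\av\cdot$ denote its mean. For functions of $(t,s,\theta,\alpha)$, we write $O_s(\lambda^k)$ for $\lambda^k$ times a slow function.

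\begin{proposition}[Approximate solution]\label{approx}
There are $\lambda=\lambda(V)\to0$, with $1/\lambda\in\mathbb N$ and $V$ slow, and functions
\[
\tilde\Phi=\Phi+\lambda\Phi_1+O_s(\lambda^2),\quad\tilde p=p_0+O_s(\lambda),\quad\tilde a=a_0+O_s(\lambda),\quad h=h_0+O_s(\lambda),
\]
with the following properties.
\begin{enumerate}
\item[(a)] $p_0\to p$ in $C^\infty$, and $a_0$ is the stream of $(\Phi,p_0)$ with $v=V\cos2\pi\alpha$. Each derivative of $a_0,h_0,1/h_0,\Phi_1$ is bounded by a power of $V$. Also $h_0>0$ and $\partial_\alpha\Phi_1=h_0-\av{h_0}$.
\item[(b)] $\av{a_0^jh_0}\to M_j$ uniformly for $j\le4$. The error is negligible for $j=0$, and for $j=1$ at $t=0$. At $t=0$, the image $P_V$ of $h_0\,d\alpha$ under $a_0$ is at most $(1+o(1))P\,da$ plus a measure of mass $O(V^{-20})$ supported in $|a|\le2V$.
\item[(c)] On setting $\alpha=\theta/\lambda$, we have $h=\partial_\theta\tilde\Phi$ and $h_t+(\tilde ah)_s=0$. The field
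\[
\tilde u(t,\tilde\Phi,s)=(\tilde\Phi_t+\tilde a\tilde\Phi_s,\ \tilde a)
\]
is divergence-free on $\T^2$, is symmetric under $x\mapsto-x$, and solves \eqref{E} with pressure $\tilde p$ and a negligible force. Both $\tilde u$ and its flow are moderate.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Leading order.} Let $\chi_V(v)=\chi(v/V)$, where $0\le\chi\le1$ equals one near zero and is supported in $(-\frac12,\frac12)$. Consider $\chi_Vf$ plus $V^{-20}$ times the image of $d\alpha$ under $v=V\cos2\pi\alpha$. By Proposition \ref{streams}, this profile solves \eqref{lam} up to $O(V^{-7})$ in every $C^k$. Proposition \ref{correction}, with $j=M_1(0)$, gives a pressure $p_0$ and a Schwartz correction $g_0=O(V^{-7})$. Put
\[
m_0(\sigma,\theta,\alpha)=\pi V|\sin2\pi\alpha|\,\chi_V\,(f+g_0)+V^{-20},\qquad h_0=m_0(\ell)\,\ell_s.
\]
For large $V$ we have $f+g_0>0$. Inserting $\chi_V$ in front of $g_0$ changes the moments by $O(V^{-\infty})$.

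\emph{Higher orders.} We seek formal series $\Phi+\sum_{k\ge1}\lambda^k\Phi_k$, $\sum\lambda^kp_k$ and $\sum\lambda^km_k$, with $\av{\Phi_k}=0$. Let $a,\ell,A$ be the Taylor series in $\lambda$ given by Proposition \ref{streams} at $v=V\cos2\pi\alpha$, and let $h=m(\ell)\ell_s$. Then \eqref{stream} and $h_t+(ah)_s=0$ hold identically. The remaining Euler equations are
\begin{equation}\label{two}
(\partial_\theta+\lambda^{-1}\partial_\alpha)\Phi=h,\qquad(\partial_\theta+\lambda^{-1}\partial_\alpha)p=-hA.
\end{equation}
At order $\lambda^k$, their mean-free parts determine $\Phi_{k+1}$ and $p_{k+1}-\av{p_{k+1}}$. For $k=0$ their means hold up to $O(V^{-\infty})$. For $k\ge1$ the means require
\[
\av{h_k}=0,\qquad\partial_\theta\av{p_k}+\av{(hA)_k}=0.
\]
Take $m_k=\pi V|\sin2\pi\alpha|\chi_Vg_k$. These conditions are affine in $(\av{p_k},g_k)$. Up to the cut-off, their linear part is the derivative in Proposition \ref{correction}, and we apply its right inverse. Mass conservation gives $\partial_t\oint\av{h_k}=0$. The parities are correct, because under $(\theta,\alpha)\mapsto(-\theta,-\alpha)$ each $\Phi_k$ is odd and $p_k,m_k$ are even.

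By induction and Proposition \ref{streams}, the sources at order $k$ are $V^{C_k}$ times a bounded family in $C^\infty$ of $(t,s,\theta)$. The exponent does not depend on the number of derivatives: a time derivative produces a factor $v$ only together with some $\partial_\sigma m_i$, which decays rapidly in $v$. Hence $V^{-C_k}g_k$ is bounded in the Schwartz space, and the cut-off again costs $O(V^{-\infty})$.

\emph{Summation.} We have countably many errors which are $O(V^{-\infty})$, and none depends on $\lambda$. Let $\log(1/\lambda)/\log V\to\infty$ so slowly that they are all negligible. Truncate the series at an order which tends to infinity slowly enough. Then all the equations hold up to negligible errors.

Finally define $h$ exactly by the first equation in \eqref{two}. By the recursion, $\oint\Phi_k$ is independent of $t$ for $k\ge1$, and hence so is $\oint h$. We may therefore put $\tilde a=a-h^{-1}\partial_s^{-1}(h_t+(ah)_s)$, which is a negligible change. The flow of $\tilde u$ preserves $\theta$, and preserves $\ell$ up to a negligible error. It is thus moderate.
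\end{proof}

The gradient of $\tilde u$ has size at least $1/\lambda$, so a negligible force is not harmless in the initial value problem. However, we may adjust the initial datum. By duality, this calls for an estimate on test functions which vanish at both ends of the time interval.

\begin{proposition}[Adjoint estimate]\label{apriori}
Let $\omega=\operatorname{curl}\tilde u$, and let $\varphi\in C_c^\infty((0,1)\times\T^2)$ be odd in $x$. Put
\[
\xi=(\varphi_y,-\varphi_x),\qquad\psi=(\partial_t+\tilde u\cdot\nabla)\varphi,\qquad G=-\Delta\psi+\xi\cdot\nabla\omega.
\]
If $c_0$ is small, then $\|\varphi\|_{L^2L^2}\le\lambda^{-5}\|G\|_{L^2L^2}$ for all large $V$.
\end{proposition}
\begin{proof}
We drop the tildes and use coordinates $(t,s,\theta)$, with $\alpha=\theta/\lambda$. Integrals are taken with respect to $dt\,ds\,d\theta$, and $\|F\|^2=\int hF^2$ is the physical norm. The material derivative is $D$, and $\int hDF=0$ if $F$ vanishes at $t=0,1$. Both $h$ and $1/h$ are slow. Put
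\[
U=D\Phi,\quad b=a_\theta,\quad n=\varphi_s,\quad g=-\varphi_\theta,\quad\zeta=g/h,\quad Z=D\zeta-a_s\zeta.
\]
Then $\xi=ne_x+\zeta\mathbf t$, with $\mathbf t=(\Phi_s,1)$, and
\begin{equation}\label{kin}
n_\theta=-g_s,\qquad Dg=hZ,\qquad\psi_s=Dn+a_sn,\qquad\psi_\theta=bn-Dg.
\end{equation}
Normalise so that $\|Dn\|^2+\|Z\|^2=1$. Let $\beta$ solve $D\beta=a_s\beta$ with $\beta(0)=1$. Since $\ell_s=1+O(\delta_0)$, we have $\frac12\le\beta\le2$. As $Z=\beta D(\zeta/\beta)$, Hardy's inequality along trajectories gives
\begin{equation}\label{hardy}
\|n/t\|+\|\zeta/t\|\le C,
\end{equation}
with $C$ absolute. In particular $\|\varphi\|\le C$. It suffices to obtain a contradiction from $\|G\|\le\lambda^4$. In this proof a quantity is \emph{tiny} if it is $O(\lambda^c)$ for some $c>0$.

\emph{Step 1: the second variation.} Let $\mathbf A=Du$ and $Q=\int h(|D\xi|^2+\xi\cdot(\xi\cdot\nabla)\mathbf A)$. We have $D\xi=(\psi_y,-\psi_x)+\xi\cdot\nabla u$ and $\nabla\mathbf A=D\nabla u+(\nabla u)^2$. Integration by parts gives
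\[
Q=\int h\,(|\nabla\psi|^2-\omega\,\xi\cdot\nabla\psi)=\int h\psi G.
\]
Since $\|\psi\|\lesssim\lambda^{-1}$, $Q$ is tiny.

On the other hand, $\operatorname{curl}\mathbf A$ is negligible, $D(\zeta\mathbf t)=Z\mathbf t+\zeta u_s$, and $Du_s=\mathbf A_s-a_su_s$. Expand the integrand of $Q$ and discard $D(\zeta^2\mathbf t\cdot u_s+2n\zeta U_s)$. Up to a negligible error, this gives
\begin{equation}\label{Q}
Q=\int h\big((Dn+\Phi_sZ)^2+Z^2-2U_snZ\big)+I,\qquad I=\int A_\theta n^2.
\end{equation}
The two squares contribute at least $\frac12$. We show that the other terms are smaller.

\emph{Step 2: separation of frequencies.} Let $J$ be an even mollifier in $s$ at scale $r=\lambda^{1/4}$. Write $F^\flat=JF$ and $F^\sharp=F-JF$. If $c$ has slow derivatives in $s$, then
\begin{equation}\label{comm}
\|[J,c]F\|\lesssim r\|F\|,\qquad\|[J,c]F_s\|\lesssim\|F\|.
\end{equation}
Hence $\|Dn^\flat\|+\|Dn^\sharp\|+\|Dg^\sharp\|\lesssim1$. The function $\varphi^\sharp$ is the convolution of $n$ with a kernel of bounded variation supported in $[-r,r]$. Commuting $D$ with this convolution, we find that $\Psi=D\varphi^\sharp$ satisfies
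\begin{equation}\label{Psi}
\|\Psi\|\lesssim r,\qquad\Psi_s=Dn^\sharp+a_sn^\sharp,\qquad bn^\sharp=\Psi_\theta+Dg^\sharp.
\end{equation}

Let $\bar n$ be the average of $n^\flat$ over each cell $k\lambda<\theta<(k+1)\lambda$. By \eqref{kin}, $\partial_\theta n^\flat=-\partial_sJg$ and $g_t=hZ-ag_s$. Therefore $n^\flat-\bar n$ and its first derivatives in $(t,s)$ have norm $\lesssim\lambda r^{-2}=\lambda^{1/2}$. By Proposition \ref{approx}(b), the cell average of $h|\bar n_t+a\bar n_s|^2$ is at least $\frac12\Theta\bar n_s^2$. Thus
\begin{equation}\label{low}
\int\Theta\,\bar n_s^2\le2\|Dn^\flat\|^2+o(1),\qquad\|n^\flat_s\|\lesssim1.
\end{equation}

\emph{Step 3: $\|n^\sharp\|$ is tiny.} By \eqref{Psi} and integration by parts,
\[
\lambda^2\int b^2(n^\sharp)^2=\lambda^2\int\big(-b_\theta\Psi n^\sharp-g^\sharp(b\Psi)_s+bn^\sharp Dg^\sharp\big)\lesssim r.
\]
Now $\lambda b=-2\pi Va_v\sin2\pi\alpha+O_s(\lambda)$, with $a_v$ close to one. Let $\kappa=\lambda^{1/16}$. It follows that $n^\sharp$ has tiny norm on $\{|\sin2\pi\alpha|\ge\kappa\}$.

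Near the remaining leaves we use the equation. Let $\chi(\alpha)\ge0$ equal one where $|\sin2\pi\alpha|\le\kappa$ and vanish where $|\sin2\pi\alpha|\ge2\kappa$, with $|\chi'|\le C/\kappa$. Comparison with $\bar n$ shows that $n^\flat$ has tiny norm on $\operatorname{supp}\chi$. Hence $n$ has tiny norm on $\operatorname{supp}\chi'$.

We have $\omega=\gamma^2b/h-U_s-a_s\Phi_s$. On $\operatorname{supp}\chi$, this gives $|b|\lesssim\kappa/\lambda$ and $|\lambda^2\omega_\theta|^{-1}\lesssim1$. Multiply
\[
-h\Delta\psi+n\omega_\theta+g\omega_s=hG
\]
by $\lambda^2\mu\psi_s$, where $\mu=(1-t)\chi h\beta^2/(\lambda^2\omega_\theta)$, and integrate. Since $\beta\psi_s=D(\beta n)$, the second term gives $\frac12\int\chi h\beta^2n^2$. The third term and the right side are tiny.

For the first term, write $h\Delta=\operatorname{div}(H\nabla)$ in the variables $(s,\theta)$, where $H^{ss}=h$, $H^{s\theta}=-\Phi_s$ and $H^{\theta\theta}=\gamma^2/h$. It gives
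\[
\lambda^2\int\Big(\psi_s\,H\nabla\mu\cdot\nabla\psi-\tfrac12(\mu H)_s\nabla\psi\cdot\nabla\psi\Big).
\]
On $\operatorname{supp}\chi$ we have
\[
|\nabla\psi|\lesssim\kappa\lambda^{-1}|n|+|Z|+|Dn|,\qquad|\mu_\theta|\lesssim\lambda^{-1}(1+|\chi'|),\qquad|\mu|+|\mu_s|\lesssim1.
\]
So the integral is $\lesssim\kappa+\lambda/\kappa+\|n1_{\operatorname{supp}\chi'}\|$, which is tiny. Thus $n$, and hence $n^\sharp$, has tiny norm on $\{\chi=1\}$. This proves the claim.

Since $Dn^\flat=JDn+[a,J]n^\flat_s+[a,J]n^\sharp_s$, we now get $\|Dn^\flat\|\le1+o(1)$. By \eqref{low}, $\int\Theta\bar n_s^2\le3$.

\emph{Step 4: reduction of $I$.} By \eqref{A}, $A=A_0+A_1a+A_2a^2$ up to a negligible error. The $A_i$ have slow first derivatives in $\theta$, by \eqref{two}. With $B=A_1+2A_2a$, both $A_\theta-Bb$ and $B_\theta-2A_2b$ are therefore $\lesssim1$. Write $\simeq$ for equality up to a tiny error. By \eqref{Psi} and Step 3,
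\[
\int A_\theta(n^\sharp)^2\simeq\int Bn^\sharp\Psi_\theta\simeq-2\int A_2\Psi\,bn^\sharp-\int Bg^\sharp Dn^\sharp.
\]
In the first integral substitute $bn^\sharp=\Psi_\theta+Dg^\sharp$ and integrate $\Psi\Psi_\theta$ by parts. In the second move $D$ off $n^\sharp$. Both are tiny.

Next, $n_\theta=-g_s$ gives
\[
\int A_\theta(n^\flat)^2=-2\int g^\flat(An^\flat)_s,\qquad\int A_\theta n^\flat n^\sharp=-\int g^\sharp(An^\flat)_s-\int g^\flat(An^\sharp)_s.
\]
By \eqref{comm} and $Jn_s^\sharp=(1-J)n_s^\flat$, we have $\int g^\flat(An^\sharp)_s\simeq\int g^\sharp An_s^\flat$. Hence
\[
I\simeq-2\int(g+g^\sharp)A\bar n_s-2\int gA_s\bar n.
\]

\emph{Step 5: conclusion.} By \eqref{hardy} and \eqref{Q}, with $C$ absolute,
\[
Q\ge\tfrac12-C\big(\|tA\bar n_s\|+\|tA_s\bar n\|+\|U_s\bar n\|\big)-o(1).
\]
By \eqref{A} and Proposition \ref{streams}, $|A|+|A_s|+|U_s|\le C([\Phi]+\lambda^{1/2})\av a^2$, where $[\Phi]$ refers to the laminate. Averaging over cells and using L.2, we bound the squares of the three norms by
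\[
Cc_0\int\big(\Theta\bar n_s^2+M_0\bar n^2/t^2\big)+o(1)\le Cc_0+o(1).
\]
So $Q\ge\frac14$ if $c_0$ is small. This contradicts Step 1.
\end{proof}

\begin{proposition}[Exact solution]\label{exact}
There are smooth solutions $u_V$ of \eqref{E}, symmetric under $x\mapsto-x$, such that $u_V-\tilde u$ is negligible in $L^\infty H^k$ for every $k$. They satisfy P.1.
\end{proposition}
\begin{proof}
Let $X_t$ be the flow of $\tilde u$. All scalar functions below are odd in $x$. Let $b[w]$ be the pull-back by $X_t$ of the mean-zero velocity with vorticity $w\circ X_t^{-1}$, and let $\cK w=b[w]\cdot\nabla(\omega\circ X)$. Both operators map $H^k$ to $H^{k+1}$ with moderate norm, for all $k\in\mathbb Z$. The vorticity $\omega+w\circ X^{-1}$ is exactly transported if
\begin{equation}\label{w}
Lw+b[w]\cdot\nabla w=F,\qquad L=\partial_t+\cK,
\end{equation}
where $F=-\partial_t(\omega\circ X)$ is negligible.

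In Eulerian variables $L^*\varphi=\Delta^{-1}G$. By Proposition \ref{apriori} and duality, there is a linear map $y\mapsto w_1$ from $L^2L^2$ to $L^2H^{-2}$, of moderate norm, with $Lw_1=y$. The equation then bounds $w_1(0)$ in $H^{-2}$. Let $\Pi$ project onto frequencies at most $R$, and put
\[
w_2=\sum_{j=0}^2\Big(-\int_0^t\cK\Big)^j(1-\Pi)w_1(0),\qquad Lw_2=\cK\Big(\int_0^t\cK\Big)^2(1-\Pi)w_1(0).
\]
The last operator gains three derivatives, so $\|Lw_2\|_{L^2L^2}\le\frac12\|y\|_{L^2L^2}$ for a moderate $R$. Applying a Neumann series to $y\mapsto w_1-w_2$, we obtain a right inverse $\mathcal R$ of $L$ whose initial values lie in the range of $\Pi$. The identity $w=w(0)+\int_0^t(y-\cK w)$ shows inductively that $\mathcal R:L^2H^k\to L^\infty H^k$ is moderate for all $k\ge0$.

Fix $k\ge4$, and let $\|y\|_{L^2H^k}\le2\|F\|_{L^2H^k}$. Put $w^0=\mathcal Ry$, and solve
\[
w_t+b[w]\cdot\nabla w=w^0_t,\qquad w(0)=w^0(0).
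\]
The data are negligible, so the usual $H^k$ energy estimate gives a negligible solution on $[0,1]$. Its dependence on $y$ is Lipschitz in $H^{k-1}$, with moderate constant. Equation \eqref{w} becomes
\[
y=F+\cK\int_0^tb[w]\cdot\nabla w.
\]
Here $\cK$ regains the derivative lost by the quadratic term. The right side therefore preserves our ball and is a contraction in $L^2H^{k-1}$. The fixed point is smooth, since $w(0)$ is a trigonometric polynomial and the planar Euler equations propagate smoothness.

The mean of $\tilde u$ has negligible time derivative, which we remove by a negligible time-dependent translation in $y$. Letting $k\to\infty$ slowly with $V$ gives the first claim. P.1 follows from Proposition \ref{approx}(b), on changing variables to $(s,\theta)$.
\end{proof}

\section{Refinement}\label{s7}

It remains to find a laminate which starts from $u_V(0)$, but whose mean flow soon loses the oscillation of period $\lambda$.

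\begin{proposition}[Refinement]\label{refine}
The set $\mathfrak F$ of heating families satisfies the hypothesis of Theorem \ref{scheme}.
\end{proposition}
\begin{proof}
Let $\cL=(\Phi^\eps,p^\eps,f^\eps)$ and $\eta>0$ be given. Apply Section \ref{s6} to the laminate with $\eps=0$. This gives $u_V$ and P.1. Fix $\eps_1>0$ so small that the mean flow and energy at $\eps_1$ are within $\eta/2$ of those at $0$. The new family will be indexed by $\eps\in[\eps_1,2\eps_1]$, after which we shift the index. In this proof, estimates $O_s(\lambda)$ include derivatives in $(t,s,\eps)$, but not in $\theta$.

\emph{Step 1: new initial leaves.} Let $B$ be a large power of $V$, to be fixed in Step 4. Put
\[
\theta'=\theta+\lambda B\sin2\pi\theta\sin2\pi s,\qquad Y_0(s,\theta)=\Phi^0(0,s,\theta').
\]
Write $(u_1,u_2)$ for $u_V(0)$ evaluated at $(Y_0,s)$, and put
\[
Y_1=u_1-u_2\,\partial_sY_0,\qquad j=u_2\,\partial_\theta Y_0.
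\]
Since $u_V$ is divergence-free, $\partial_\theta Y_1+j_s=0$. A laminate satisfies P.2 if $\Phi(0)=Y_0$, $\Phi_t(0)=Y_1$ and $M_1(0)=j$.

At $t=0$, the map $\alpha\mapsto z=\alpha+\Phi_1/\av{h_0}$ is a diffeomorphism of $\T$ with $dz=h_0\,d\alpha/\av{h_0}$. Let $\mathfrak a(s,\theta,z)$ be $a_0$ in this variable. By Propositions \ref{approx} and \ref{exact},
\begin{equation}\label{u2}
u_2=\mathfrak a(s,\theta,\theta'/\lambda)+O_s(\lambda),\qquad\partial_\theta Y_0=\av{h_0}+O_s(\lambda).
\end{equation}

\emph{Step 2: the new profile.} Let $\rho\ge0$ be an even mollifier in $a$, and put
\[
\mathfrak d(s,\theta,z,a)=\av{h_0}\,\rho(a-\mathfrak a(s,\theta,z))-\rho*P_V(a).
\]
This has mean zero in $z$ and integral zero in $a$. Let $d^\eps$ be the profile whose initial distribution on the leaf $(\Phi^\eps,p^\eps)(\theta)$ is $T_\eps\mathfrak d(s,\theta,\theta'/\lambda,\cdot)$. It is supported in $|v|\le CV$ and has slow norms. Set $f'=f^\eps+d^\eps$.

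Integrating \eqref{heat} gives $P^\eps-T_\eps P^0\ge c\,\eps_1\av a^{-10}$. By L.1 and Proposition \ref{approx}(b), we have $\rho*P_V\le(1+\delta)P^0$ for any given $\delta>0$, provided that $\rho$ is narrow and $V$ is large. We fix $\rho$ accordingly, independently of $V$. Then
\begin{equation}\label{floor}
f'\ge c'\av v^{-10},
\end{equation}
with $c'>0$ independent of $V$. Moreover, adding $T_\eps\mathfrak d$ does not change the left side of \eqref{heat}.

\emph{Step 3: the new fields.} Compute the moments of $d^\eps$ on the old leaves, and expand $\mathfrak d$ in a Fourier series in $z$. Each moment has the form $\sum_{k\ne0}e^{2\pi ik\theta/\lambda}c_k(t,s,\theta,\eps)$, where $k^2c_k$ is slow uniformly in $k$, including its derivatives in $\theta$. Its primitive in $\theta$ is therefore $O_s(\lambda)$. Define
\begin{gather*}
\Phi^*=\Phi^\eps+\int_0^\theta M_0[d^\eps]-\theta\int_0^1M_0[d^\eps],\qquad p'=p^\eps-\int_0^\theta\cA[d^\eps],\\
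\Phi'=\Phi^*+(Y_0-\Phi^*(0))+t\,(Y_1-\Phi^*_t(0)).
\end{gather*}
The triple $(\Phi',p',f')$ is symmetric, and $\oint\Phi'_\theta$ is independent of $t$.

Since $T_\eps$ preserves momentum, Proposition \ref{approx}(b) shows that at $t=0$ we have $M_0[f']=\av{h_0}$ and $M_1[f']=\av{h_0}\mathfrak a$, up to negligible errors. By \eqref{u2}, these are $\partial_\theta Y_0$ and $j$ up to $O_s(\lambda)$. Hence the two terms added to $\Phi^*$ have $\theta$-derivatives $O_s(\lambda)$. They vanish at $\theta=0$, so they are $O_s(\lambda)$ themselves.

It follows that $(\Phi',p')=(\Phi^\eps,p^\eps)+O_s(\lambda)$. Passing from the old leaves to the new ones therefore changes the moments of $f'$ by $O_s(\lambda)$. Thus the error $r$ of Proposition \ref{correction} is $O_s(\lambda)$, and $\Phi'_\theta>0$ by \eqref{floor}. Also $m(\theta)\le C\iint\av vf'\,d\sigma\,dv+C$, with $f'$ taken at $\eps_1$. The integral of this bound in $\theta$ is bounded, as the contribution of $d^{\eps_1}$ averages out.

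Proposition \ref{correction} now gives an exact solution of \eqref{lam}, with leaves $\Phi'$ and $M_1(0)=j$, after changes of size $O_s(\lambda)$. Its leaves are small. Properties L.1 and \eqref{heat} follow from Step 2, and P.2 holds for every $\eps$.

\emph{Step 4: phase mixing.} We claim that for $i\le4$, on the old leaves,
\begin{equation}\label{mix}
|M_i[d^\eps]|\le V^C,\qquad|M_i[d^\eps]|\le V^Ct^{-2}\big(B|\sin2\pi\theta|\big)^{-1/2},
\end{equation}
with $C$ independent of $B$. The first bound is immediate.

For the second, let $s_0(t,s,v)$ be the initial position of the particle of stream $v$ which is at $s$ at time $t$. Differentiating $D\ell=0$ gives $D\ell_v=-a_v\ell_s$, so $-\partial_vs_0$ is comparable to $t$. The $k$th Fourier mode of $\mathfrak d$ contributes an integral in $v$ with oscillating factor $\exp(2\pi ikB\sin2\pi\theta\sin2\pi s_0)$. Use $s_0$ as the variable of integration. The amplitude is then supported in an interval of length $O(V)$, and has total variation at most $V^Ct^{-2}k^{-2}$. Van der Corput's lemma and summation in $k$ prove \eqref{mix}.

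Let $\Sigma$ be the set where $t\le B^{-1/10}$ or $|\sin2\pi\theta|\le B^{-1/10}$. We take $B$ to be a sufficiently large power of $V$.

Outside $\Sigma$, the new moments differ from the old ones by $O(V^CB^{-1/4})$, which tends to zero. The strict inequality L.2 therefore persists there, and the two mean flows are uniformly close.

On $\Sigma$ we have $t[\Phi']=O(B^{-1/10})$, because the leaves $\theta=0$ and $\theta=\frac12$ are flat and stationary. There $M_0+M_4\le V^C$, while $M_0$ and $\Theta$ are bounded below by \eqref{floor}. So L.2 holds on $\Sigma$ as well, and we have constructed $\cL_V\in\mathfrak F$.

The contribution of $\Sigma$ to $\|\bar u[\cL_V]\|_{L^2L^2}^2$ is at most $C\int_\Sigma(M_0+M_2)=O(V^CB^{-1/10})$. Hence $\bar u[\cL_V]$ converges in $L^2L^2$ to the old mean flow at $\eps_1$. By the averaging in Step 3, $e[\cL_V]$ converges to the old energy at $\eps_1$. This proves P.3 for large $V$.
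\end{proof}

\begin{theorem}[An inviscid limit which does not solve Euler]\label{main}
Let $d\in\{2,3\}$ and $\eta>0$. There exist a divergence-free $u_0\in L^2(\T^d)$ and a sequence $\nu_n\to0$ such that the Leray--Hopf solutions $u^{\nu_n}$ with datum $u_0$ are unique, and converge weakly-$*$ in $L^\infty([0,1];L^2)$ to a field $\bar u$ with the following properties.
\begin{enumerate}
\item[(i)] $\bar u$ is not a weak solution of \eqref{E} on $(0,1)\times\T^d$.
\item[(ii)] $\|\bar u\|_{L^2L^2}\le\eta\|u_0\|_{L^2}$, although $\nu_n\int_0^t\|\nabla u^{\nu_n}\|_{L^2}^2\to0$ for every $t<1$.
\item[(iii)] The average of $\|\bar u(t)\|_{L^2}^2$ is larger over $(\frac13,1)$ than over $(0,\frac13)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{2D}(c) it suffices to treat $d=2$. Take $\cL_1$ from Proposition \ref{base}, with $\|\bar u[\cL_1]\|_{L^2L^2}<\eta\,e[\cL_1]^{1/2}$. The field $\bar u[\cL_1]$ is smooth, vanishes for $t\le\frac13$, and does not vanish identically. Smooth solutions of \eqref{E} conserve energy, so it is not a weak solution.

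By Proposition \ref{refine} we may apply Theorem \ref{scheme}, with a tolerance $\eta'$ as small as we wish. Weak solutions are strongly closed in $L^2L^2$, so (i) holds for small $\eta'$. So do (iii) and the first part of (ii). The convergence is weak-$*$ in $L^\infty L^2$ by the energy bound. Finally, the energy equality gives
\[
2\nu_n\int_0^1(1-t)\|\nabla u^{\nu_n}\|_{L^2}^2\,dt=\|u_0\|_{L^2}^2-\|u^{\nu_n}\|_{L^2L^2}^2\to0,
\]
which completes the proof of (ii).
\end{proof}

\end{document}
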